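\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainI}{Main Theorem (Part I)}
\newtheorem*{mainII}{Main Theorem (Part II)}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\Alph{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lp}{\Lambda_{+}}
\newcommand{\Lpp}{\Lambda_{++}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\swath}{\mathrm{Swath}}
\newcommand{\pk}{p^{(n-k)}_e}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sep}{\begin{center}$\diamond\quad\diamond\quad\diamond$\end{center}}

\begin{document}

\title[The Iteration Complexity of Hyperbolic Programming]{The Iteration Complexity of Hyperbolic Programming\\ {\small (with Derivative Polynomials of Every Degree)}}
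\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Renegar showed that the central path of a hyperbolic program is generated by quadratic derivative polynomials, and suggested that derivative polynomials of higher degree might lead to optimality faster. We determine the largest possible gain. Let the program have degree $n$, and allow an algorithm one derivative polynomial of degree $k$ per iteration. Equivalently, allow it the first $k$ derivatives of the logarithmic barrier at one point. For all $2\le k\le n$, the optimal number of iterations for halving the duality gap is $\sqrt n\,(\ln k)/k^{3/2}$, up to absolute multiplicative and additive constants.

The upper bound is attained by a deterministic method with polynomial work per iteration. The lower bound holds for all randomized algorithms, with exact data and unlimited computation. In particular, the square-root bound of interior-point methods is optimal for each fixed $k$, and a bounded number of iterations suffices exactly when $k$ is at least of order $(n\ln^2 n)^{1/3}$.
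\end{abstract}

\maketitle

\section{{\bf Introduction}}

A homogeneous polynomial $p$ of degree $n$ on a Euclidean space $\E$ is \emph{hyperbolic} in direction $e$ if $p(e)>0$ and $t\mapsto p(x+te)$ is real-rooted for every $x$. Write $\Lpp$ for the component of $\{p>0\}$ that contains $e$, and $\Lp$ for its closure. By G\aa rding's theorem \cite{garding}, these cones are convex and $p$ is hyperbolic in every direction from $\Lpp$. A \emph{hyperbolic program} is a problem
\[
\min\{c^*x:\ Ax=b,\ x\in\Lp\}. \tag{HP}
\]
The product of the coordinates gives linear programming, and the determinant gives semidefinite programming. G\"uler \cite{guler} showed that $-\ln p$ is a self-concordant barrier. Hence the methods of Nesterov and Nemirovski \cite{nn} halve the duality gap in $O(\sqrt n)$ iterations, each using two derivatives of the barrier at one point.

The \emph{derivative polynomials} $p^{(i)}_e(x):=D^ip(x)[e,\dots,e]$ are again hyperbolic, and their cones contain $\Lp$ \cite{renegar06}. In \cite{swaths}, Renegar replaced $\Lp$ by one of these cones and moved $e$ towards the solution of the relaxed problem. He proved that this flow leads to optimality, and that it includes the central path when the derivative polynomial is quadratic. His motivating question was whether higher degrees give methods that outperform interior-point methods. The purpose of this paper is to answer that question for the number of iterations, with matching upper and lower bounds for every degree.

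Earlier algorithms in this framework use quadratic cones and match the $O(\sqrt n)$ bound (Chua \cite{chua}; Renegar and Sondjaja \cite{rs}), or use higher degrees to obtain fast local convergence for linear programs (Zinchenko \cite{zinchenko}). Power-series methods such as \cite{mar} use higher derivatives, but their bounds do not go below $\sqrt n$. Smaller bounds have been obtained by changing the barrier when the dimension is small \cite{ls,sz}, and for specially structured problems \cite{vladu}. Lower bounds such as those of \cite{dnt,agv} apply to methods that follow a central path. We know of no earlier published result giving either a worst-case gain from higher degree, or a limit on that gain valid for all algorithms.

The closest precedent for our estimates is univariate. Anari, Oveis Gharan, Saberi and Srivastava \cite{aoss} used Chebyshev polynomials to prove nearly matching bounds on how well the top $k$ coefficients of a real-rooted polynomial determine its largest root. Other sources of ideas are identified in the next section.

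\section{{\bf Overview of Results}}

As in \cite{swaths}, we assume that $b\neq0$, that $A$ is surjective, that $c^*$ is not in the image of $A^*$, and that $\Lp$ is regular (contains no line). The optimal value of HP is $\val$. For $e\in\Lpp$ put
\[
g_e^*:=Dp(e)/p(e).
\]
This functional lies in the dual cone $\Lp^*$, and $g_e^*e=n$. A point $e\in\Lpp$ with $Ae=b$ is on the central path, with parameter $\eta>0$, if $g_e^*=\eta c^*$ on $\ker A$. In that case $g_e^*/\eta$ is a feasible dual slack, with duality gap $n/\eta$.

Fix $2\le k\le n$. An \emph{algorithm of degree $k$} is given $n$, $A$, $b$, $c^*$, and a point $e_0$ of the central path with its parameter $\eta_0$. In each \emph{iteration} it names a direction $e\in\E$ and receives the polynomial $\pk$, which has degree $k$. It has no other access to $p$. Its goal is an \emph{$\epsilon$-solution}, that is, a feasible $x$ with
\[
c^*x-\val\le\epsilon\,n/\eta_0 .
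\]
By homogeneity,
\begin{equation}\label{e.jet}
\pk(x)=\tfrac{(n-k)!}{k!}\,D^kp(e)[x,\dots,x],
\end{equation}
and $D^kp(e)$ determines the derivatives of lower order at $e$. So for $e\in\Lpp$, an iteration reveals exactly the Taylor expansion of $-\ln p$ to order $k$ at $e$. The usual barrier methods have degree $2$. A method that works only with the relaxations of degree $k$ from \cite{swaths} has degree $k$.

\begin{mainI}
For all $2\le k\le n$ there is a deterministic algorithm of degree $k$ that, for $0<\epsilon\le\frac12$, finds an $\epsilon$-solution in
\[
O\Big(\Big(1+\frac{\sqrt n\,\ln k}{k^{3/2}}\Big)\ln\frac1\epsilon\Big)
\]
iterations, where the implied constant is absolute. All its directions $e$ are strictly feasible. In each iteration, the number of real arithmetic operations, and of evaluations of $\pk$ and its gradient, is polynomial in $n$ and $\dim\E$.
\end{mainI}

The matching lower bound holds even if many directions may be named at once. Algorithms are only required to be measurable.

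\begin{mainII}
There is an absolute constant $c_0>0$ with the following property. Let $2\le k\le n$ and $B\ge1$ be integers. Suppose a randomized algorithm of degree $k$ names up to $B$ directions per iteration, feasible or not, and makes fewer than
\[
\Big\lfloor c_0\,\frac{\sqrt n\,\ln k}{k^{3/2}}\Big\rfloor
\]
iterations. Then there is a hyperbolic program of degree $n$, with $\dim\E\le(nB)^{81}$, on which it finds a $\frac12$-solution with probability at most $1/n$.
\end{mainII}

Thus no fixed number of derivatives improves on $\sqrt n$ by more than a constant factor. Degree $k=n^{\alpha}$ with $0<\alpha<\frac13$ gives exactly the order $n^{(1-3\alpha)/2}\ln n$. The gap can be halved in $O(1)$ iterations if and only if $k=\Omega((n\ln^2n)^{1/3})$.

We note the limits of these statements. Part I counts iterations; it does not improve the best bounds on total arithmetic cost, and its constants are large. Its algorithm uses the polynomials of \cite{swaths} but is not a discretization of the flow studied there. Part II concerns one halving of the gap, for general hyperbolic polynomials. It makes no claim about the factor $\ln(1/\epsilon)$, or about linear and semidefinite programs with their standard barriers.

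\sep

The algorithm works in a wide, one-sided neighborhood of the central path. For linear functionals, write $s^*\succeq w^*$ if $s^*-w^*\in\Lp^*$. Call a triple $(e,s^*,\eta)$ with $\eta>0$ \emph{$\Delta$-central} if
\[
e\in\Lpp,\quad Ae=b,\quad s^*=\eta c^*\text{ on }\ker A,\quad s^*\succeq g_e^*,\quad s^*e\le n+\Delta .
\]
Weak duality then gives $c^*e-\val\le(n+\Delta)/\eta$.

\begin{thmone}
Let $10^6\le k\le n$ and $\Delta:=\min\{n,\ k^3/(10^6\ln^2k)\}$. From a $\Delta$-central triple $(e,s^*,\eta)$ and the polynomial $\pk$, one can compute with polynomial work a $\Delta$-central triple $(e_+,s_+^*,\eta_+)$ with $\eta_+\ge(1+\sqrt{\Delta/n}\,)\,\eta$.
\end{thmone}

The cube arises as follows. Relative to $e$, the points we need to examine have only $O(\Delta/R)$ eigenvalues above a threshold $R$. A polynomial can vanish at all of these and be small on the rest of the spectrum if its degree is about $\Delta/R+\sqrt R\,\ln\Delta$. Balancing the two terms gives $\Delta\approx k^3/\ln^2k$. This device is familiar from the analysis of conjugate gradients \cite{al,sw}. The resulting polynomial depends on the point, so it does not directly define a convex subproblem. We instead use it to build dual certificates, and average them in the spirit of \cite{nor}. A retraction along rays, similar to that of \cite{mhammedi}, keeps the computation in the region where the certificates are accurate.

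Recall from \cite{swaths} that the \emph{central swath} $\swath(i)$ is the set of $e\in\Lpp$ with $Ae=b$ for which HP still has an optimal solution when $\Lp$ is replaced by the closed hyperbolicity cone of $p_e^{(i)}$. The next result places our iterates in a swath of degree about $k^3/\ln^2k$, although they are computed from polynomials of degree $k$.

\begin{thmtwo}
If $(e,s^*,\eta)$ is $\Delta$-central and $m$ is an integer with $\Delta+1<m\le n$, then $e\in\swath(n-m)$.
\end{thmtwo}

\sep

The lower bound hides a chain of constraints that can only be discovered one at a time. This plan is standard \cite{nemirovski,ah,gkns}. The standard constructions, however, use functions that are locally independent of the hidden data. That is impossible for a polynomial, so the hiding must be done differently.

Following \cite{hv}, call a polynomial $P$ with $P(0)=1$ \emph{real-zero} if for each $v$ we have $P(tv)=\prod_i(1+t\lambda_i)$ with real $\lambda_i$. We call the $\lambda_i$ the \emph{$P$-eigenvalues} of $v$; zeros may be added to or dropped from the list. Let $\mathbf u_1,\dots,\mathbf u_M$ be the standard basis of $\R^M$. The following theorem supplies one link of the chain.

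\begin{thmthree}
For each integer $K\ge32$ there is a number $\Gamma\geq K$ with $\Gamma=O(K^3/\ln^2K)$ and the following property. For every $M$ there are real-zero polynomials $q_1,\dots,q_M$ in $(x,z)\in\R\times\R^M$ such that
\begin{enumerate}
\item $q_1,\dots,q_M$ have the same terms of degree at most $K$;
\item $q_i$ is divisible by $1-x+z_i$;
\item the $q_i$-eigenvalues of $(1,\mathbf u_i)$ are non-negative;
\item the absolute values of the $q_i$-eigenvalues of any $(x,z)$ sum to at most $\Gamma\,|(x,z)|$.
\end{enumerate}
\end{thmthree}

In words, $x$ can grow large only if $z_i$ grows with it, and the first $K$ derivatives at the origin do not reveal $i$. We put one such polynomial at every vertex of a large layered graph. The product has very large degree, which we reduce by passing to a Jensen polynomial \cite{ps}. A random real-zero factor then masks the small traces left by the hidden path.

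\section{{\bf Prelude to the Analysis}}\label{s.prelude}

We prove Theorem 1 and Part I in \S\ref{s.upper}, Theorem 3 in \S\ref{s.link}, and Part II in \S\ref{s.lower}. Theorem 2 is not needed for the others and is left to \S\ref{s.swath}. This section collects the facts about hyperbolic polynomials that we use.

Fix $e\in\Lpp$. The \emph{eigenvalues} $\lambda_1(x),\dots,\lambda_n(x)$ of $x$ in direction $e$ are defined by $p(x+te)=p(e)\prod_j(t+\lambda_j(x))$. The following is standard \cite{bgls,renegar06}. A point lies in $\Lp$, in $\Lpp$, or in the lineality space of $\Lp$ exactly when its eigenvalues are all non-negative, all positive, or all zero, respectively. We have $g_e^*x=\sum_j\lambda_j(x)$. Since $\Lp$ is regular, $\|x\|_e^2:=\sum_j\lambda_j(x)^2$ is a positive definite quadratic form; let $\langle\,,\rangle_e$ be its inner product. Clearly $\|e\|_e=\sqrt n$ and $\|v\|_e\,e\pm v\in\Lp$ for all $v$. Therefore
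\begin{equation}\label{e.norms}
\|x\|_e\le g_e^*x\quad(x\in\Lp),\qquad\quad |w^*v|\le(w^*e)\,\|v\|_e\quad(w^*\in\Lp^*).
\end{equation}

For $x\in\Lpp$, the positive function $y\mapsto p(y)/Dp(y)[x]$ is concave on $\Lpp$ (see \cite{bgls} or \cite[Theorem 7]{swaths}). Taking reciprocals, and then limits in $x$, we get
\begin{equation}\label{e.convex}
y\mapsto g_y^*x\ \text{ is convex on $\Lpp$ for each $x\in\Lp$.}
\end{equation}

Let $E_j$ be the $j$th elementary symmetric function. Then
\[
\pk(x+te)=p(e)\sum_{j=0}^k\tfrac{(n-j)!}{(k-j)!}\,E_j(\lambda(x))\,t^{k-j}.
\]
So interpolation in $t$ and Newton's identities recover the power sums $\sum_j\lambda_j(x)^l$ for $l\le k$, and their gradients, from polynomially many evaluations of $\pk$ and its gradient. In particular they recover $\langle\,,\rangle_e$.

Let $r$ be a univariate polynomial of degree at most $k-1$, with antiderivative $\tilde r$. Write $r_y^*$ for the differential at $y$ of the polynomial $x\mapsto\sum_j\tilde r(\lambda_j(x))$. By the preceding paragraph, $r_y^*$ can be computed from $\pk$.

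\begin{lemma}\label{l.cert}
Let $y\in\Lpp$ have eigenvalues $\lambda_j$. Then $r_y^*e=\sum_jr(\lambda_j)$ and $r_y^*y=\sum_j\lambda_jr(\lambda_j)$. If $r(\lambda_j)\ge1/\lambda_j$ for all $j$, then $r_y^*\succeq g_y^*$.
\end{lemma}

\begin{proof}
The identities hold because $y+te$ and $y+ty$ have eigenvalues $\lambda_j+t$ and $(1+t)\lambda_j$. Let $x\in\Lp$. The Helton--Vinnikov theorem \cite{hv,lpr} gives symmetric $n\times n$ matrices $X,Y$ with
\[
p(\alpha x+\beta y+te)=p(e)\det(\alpha X+\beta Y+tI).
\]
Here $X$ is positive semidefinite and $Y$ has eigenvalues $\lambda_j$. Hence $r_y^*x=\tr(r(Y)X)\ge\tr(Y^{-1}X)=g_y^*x$.
\end{proof}

Finally, some notation for \S\S\ref{s.link}--\ref{s.lower}. For a polynomial or formal power series $f$, we write $f_l$ for its homogeneous part of degree $l$, and $\|f_l\|$ for the maximum of $|f_l|$ on the unit sphere. The norm $\sum_l\|f_l\|$ is submultiplicative. A product of real-zero polynomials is real-zero, and its list of eigenvalues is the union of the lists of the factors. If $\lambda_i$ are the $P$-eigenvalues of $v$, then
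\begin{equation}\label{e.log}
P_1(v)=\sum_i\lambda_i,\qquad(\ln P)_l(v)=\frac{(-1)^{l-1}}{l}\sum_i\lambda_i^l .
\end{equation}

\section{{\bf Proofs of Theorem 1 and Part I of the Main Theorem}}\label{s.upper}

Here is Theorem 1 again.

\begin{thm}\label{t.step}
Let $10^6\le k\le n$, $\Delta:=\min\{n,\ k^3/(10^6\ln^2k)\}$ and $\delta:=\sqrt{\Delta/n}$. From a $\Delta$-central triple $(e,s^*,\eta)$ and $\pk$, one can compute with polynomial work a $\Delta$-central triple $(e_+,s_+^*,\eta_+)$ with $\eta_+\ge(1+\delta)\eta$.
\end{thm}

\begin{proof}[Proof of Part I, assuming Theorem \ref{t.step}]
If $k<10^6$, the claimed bound is $O(\sqrt n\ln(1/\epsilon))$, and the short-step barrier method attains it \cite{nn,guler}. Otherwise start from the $\Delta$-central triple $(e_0,g_{e_0}^*,\eta_0)$ and apply the theorem repeatedly. Since $\delta\le1$, after $t$ iterations $\eta\ge2^{\delta t}\eta_0$ and $c^*e-\val\le2n/\eta$. Hence $\lceil\delta^{-1}\log_2(2/\epsilon)\rceil$ iterations suffice, and
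\[
\delta^{-1}=\max\{1,\ 1000\sqrt n\,(\ln k)/k^{3/2}\}.\qedhere
\]
\end{proof}

The proof of the theorem uses two lemmas. For the rest of the section we keep its hypotheses, so that $1\le\Delta\le n$. Eigenvalues are taken in direction $e$, and
\[
\theta:=\tfrac1{40},\qquad \bar s^*:=(1+\delta)s^*,\qquad S(\lambda):=\sum_j\frac{(\lambda_j-1)^2}{\lambda_j}=\sum_j\Big(\lambda_j+\frac1{\lambda_j}-2\Big).
\]

\begin{lemma}\label{l.poly}
Suppose $\lambda_1,\dots,\lambda_n>0$ and $S(\lambda)\le6\Delta$. For each $a\in[0,\frac12]$ there is a polynomial $u$ of degree at most $(k-1)/2$ with
\[
u(a)=1\quad\text{and}\quad\sum_{j:\ \lambda_j\ge a+\theta}\lambda_j\,u(\lambda_j)^2\le\theta^2 .
\]
\end{lemma}

\begin{proof}
Put $R:=\theta k^2/(20\ln k)^2$, so that $4\le R\le k^2$. Each $\lambda_j>R$ contributes at least $R/2$ to $S(\lambda)$. So there are at most $12\Delta/R\le k/5$ such indices $j$.

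Let $T_m$ be the Chebyshev polynomial of degree $m:=\lceil k/5\rceil$, and let $\ell$ be the affine function with $\ell(a+\theta)=1$ and $\ell(R)=-1$. Then $\ell(a)\ge1+2\theta/R$. Since $T_m(1+t)\ge\frac12(1+\sqrt{2t})^m$ for $t\ge0$,
\[
T_m(\ell(a))\ge\tfrac12\big(1+2\sqrt{\theta/R}\,\big)^m\ge\tfrac12\exp\big(m\sqrt{\theta/R}\,\big)\ge\tfrac12k^4 .
\]
Define
\[
u(t):=\frac{1-t}{1-a}\cdot\frac{T_m(\ell(t))}{T_m(\ell(a))}\cdot\prod_{j:\ \lambda_j>R}\frac{\lambda_j-t}{\lambda_j-a}.
\]
Its degree is at most $2+2k/5\le(k-1)/2$, it equals $1$ at $a$, and it vanishes at every $\lambda_j>R$. On $[a+\theta,R]$ we have $|u(t)|\le4k^{-4}|1-t|$. The sum in the lemma is therefore at most $16k^{-8}R^2S(\lambda)\le96/k\le\theta^2$.
\end{proof}

The next lemma walks from $e$ towards a trial point $e+h$. It either reaches that point, or stops where the barrier problem no longer benefits from going further. In both cases it returns a certificate.

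\begin{lemma}\label{l.line}
Given $h\in\ker A$, one can compute a point $y\in\Lpp$ on the segment from $e$ to $e+h$, and a functional $w^*$, such that
\begin{gather}
w^*\succeq g_y^*,\qquad w^*y\le n+\Delta/2,\qquad w^*e\le60n,\label{e.w}\\
(\bar s^*-w^*)(y-e)\le(\bar s^*-w^*)h.\label{e.ray}
\end{gather}
The work is polynomial in $n$, $\dim\E$ and $\|h\|_e$.
\end{lemma}

\begin{proof}
Let $I:=\lceil1+\sqrt n\,\|h\|_e/\theta^2\rceil$. We examine the points $y=e+\tau h$ for $\tau=0,\frac1I,\frac2I,\dots,1$, in this order. Their eigenvalues are $\lambda_j=1+\tau\lambda_j(h)$. From one point to the next, the eigenvalues move by a total of at most $\theta^2$. Every point examined will satisfy
\begin{equation}\label{e.inv}
\min_j\lambda_j\ge\theta\quad\text{and}\quad S(\lambda)\le6\Delta,
\end{equation}
as $y=e$ does. At each point we take the following steps, where $u$ and $\tilde u$ range over polynomials of degree at most $(k-1)/2$.

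\emph{Step 1.} Minimize $\sum_j(\lambda_j/\theta-1)u(\lambda_j)^2$ subject to $u(0)=1$, and set
\[
r(t):=\frac{1+(t/\theta-1)\,u(t)^2}{t}.
\]
This is a polynomial of degree at most $k-1$. By \eqref{e.inv}, the quadratic form being minimized is positive semidefinite, and $r(\lambda_j)\ge1/\lambda_j$ for all $j$. By Lemma~\ref{l.poly} with $a=0$, the minimum is at most $\theta$. Thus $\sum_j\lambda_jr(\lambda_j)\le n+\theta$.

\emph{Step 2.} Test whether some $\tilde u$ has $\sum_j(\lambda_j-3\theta)\tilde u(\lambda_j)^2<0$. If so, add to $r$ the positive multiple of $\tilde u^2$ whose values at the $\lambda_j$ sum to $5\Delta$. This increases $\sum_j\lambda_jr(\lambda_j)$ by at most $15\theta\Delta$.

\emph{Step 3.} Put $\widehat S:=\sum_j(r(\lambda_j)+\lambda_j-2)$, and note that $\widehat S\ge S(\lambda)$. If $\widehat S\ge5\Delta$ or $\tau=1$, stop and return $y$ and $w^*:=r_y^*$.

These steps are linear algebra on the power sums of order at most $k$, so they can be carried out from $\pk$.

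We check that \eqref{e.inv} persists. Suppose $a:=\min_j\lambda_j\le2\theta$, and let $\tilde u$ be the polynomial that Lemma~\ref{l.poly} gives for this $a$. In the sum of Step 2, the smallest eigenvalue contributes at most $-\theta$. The other eigenvalues below $a+\theta$ contribute at most $0$, and the rest contribute at most $\theta^2$. So the test succeeds, $\widehat S\ge5\Delta$, and we stop. Hence, if we do not stop, then $\min_j\lambda_j>2\theta$ and $S(\lambda)<5\Delta$. The function $t+1/t$ is $\theta^{-2}$-Lipschitz on $[\theta,\infty)$. So at the next point all eigenvalues are at least $\theta$, and $S\le5\Delta+1\le6\Delta$.

The three claims in \eqref{e.w} follow from Lemma~\ref{l.cert}, since $\theta+15\theta\Delta\le\Delta/2$ and $w^*e\le\theta^{-1}w^*y$.

If we stop at $\tau=1$, then \eqref{e.ray} is an equality. Otherwise $\widehat S\ge5\Delta$. By $\Delta$-centrality, $s^*(y-e)\ge\sum_j(\lambda_j-1)-\Delta$. By \eqref{e.w}, $w^*(y-e)\le n+\Delta/2-\sum_jr(\lambda_j)$. By the Cauchy--Schwarz inequality applied to the eigenvalues below $1$, we have $\sum_j(1-\lambda_j)\le(nS(\lambda))^{1/2}$. Together these give
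\[
(\bar s^*-w^*)(y-e)\ \ge\ \widehat S-\delta\sum_j(1-\lambda_j)-\tfrac52\Delta\ \ge\ \widehat S-(\Delta\widehat S)^{1/2}-\tfrac52\Delta\ >\ 0 .
\]
Since $y-e=\tau h$ with $0\le\tau\le1$, this implies \eqref{e.ray}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.step}]
Put
\[
\gamma:=\frac1{2(64n)^2},\qquad\xi:=\frac1{20n},\qquad T:=\Big\lceil\frac{13n}{\gamma\xi^2}\Big\rceil .
\]
Start with $h_0=0$. For $t=0,\dots,T-1$, let $y_t$ and $w_t^*$ be the output of Lemma~\ref{l.line} for $h_t$. Let $v_t\in\ker A$ be the vector with $\langle v_t,\cdot\rangle_e=\bar s^*-w_t^*$ on $\ker A$, and set $h_{t+1}:=h_t-\gamma v_t$.

Since $\bar s^*e\le4n$, the bounds \eqref{e.norms} and \eqref{e.w} give $\|v_t\|_e\le64n$. Let $a_t:=(\bar s^*-w_t^*)(y_t-e)$. Then $a_t\ge-\bar s^*e-w_t^*y_t\ge-6n$, and $a_t\le\langle v_t,h_t\rangle_e$ by \eqref{e.ray}. Therefore
\[
\|h_{t+1}\|_e^2-\|h_t\|_e^2\le2\gamma\big(\tfrac14-a_t\big)\le13\gamma n .
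\]
So every $\|h_t\|_e$ is polynomially bounded, and so is the total work. Let $\bar a$, $\bar v$, $\bar w^*$ and $e_+$ be the averages of $a_t$, $v_t$, $w_t^*$ and $y_t$. Summing the last display and using $h_T=-\gamma T\bar v$, we obtain
\[
\bar a\le\tfrac14,\qquad\|\bar v\|_e\le\xi .
\]
Define
\[
s_+^*:=\bar w^*+\langle\bar v,\cdot\rangle_e+\xi s^*,\qquad\eta_+:=(1+\delta+\xi)\,\eta .
\]
Clearly $e_+\in\Lpp$ and $Ae_+=b$. On $\ker A$ we have $\bar w^*+\langle\bar v,\cdot\rangle_e=\bar s^*$, so $s_+^*=\eta_+c^*$ there. For $x\in\Lp$, \eqref{e.norms} gives $\langle\bar v,x\rangle_e\ge-\xi g_e^*x\ge-\xi s^*x$. With \eqref{e.w} and \eqref{e.convex}, this yields
\[
s_+^*\succeq\bar w^*\succeq\frac1T\sum_tg_{y_t}^*\succeq g_{e_+}^* .
\]
It remains to bound $s_+^*e_+$. Averaging the definition of $a_t$ gives
\[
\bar s^*(e_+-e)+\bar w^*e=\bar a+\frac1T\sum_tw_t^*y_t\le n+\frac\Delta2+\frac14 .
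\]
In particular $s^*(e_+-e)\le2n$, so $s^*e_+\le4n$. Consequently
\[
s_+^*e_+=\bar s^*(e_+-e)+\bar w^*e+\langle\bar v,e\rangle_e+\xi s^*e_+\le n+\frac\Delta2+\frac14+5n\xi\le n+\Delta .\qedhere
\]
\end{proof}

\section{{\bf Proof of Theorem 3}}\label{s.link}

We will multiply $1-x+z_i$ by real-zero factors that cancel its dependence on $i$ up to degree $K$. The first lemma produces such factors. The second tells us what they must cancel.

For $t\in\R$ and $y$ in a Euclidean space, let $\omega$ and $\omega'$ be the roots of
\begin{equation}\label{e.omega}
\omega^2-t\omega+|y|^2=0 .
\end{equation}
Near $(t,y)=(1,0)$, we let $\omega=\omega(t,y)$ be the root near $1$. It is a power series in $t-1$ and $|y|^2$, and $\omega'=|y|^2/\omega$.

\begin{lemma}\label{l.absorb}
Let $m\ge2$, and let $f=f_1+\dots+f_m$ be a polynomial with $\sum_l\|f_l\|\le\frac12$. There is a homogeneous polynomial $F(t,y)$ of degree $m+1$, monic in $t$, with the following properties.
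\begin{enumerate}
\item The roots of $F(\cdot,y)$ are real and lie in $[-2|y|,2|y|]$, and the largest is at least $|y|$.
\item $\ln F(t,y)=(m+1)\ln\omega+f(y/\omega)$, up to terms of degree greater than $m$ in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g:=\exp f$. Then $g_0=1$ and $\sum_{l\ge1}\|g_l\|\le\exp(\frac12)-1<1$. Put
\[
F(t,y):=\sum_{l=0}^mg_l(y)\,\big(\omega^{m+1-l}+\omega'^{\,m+1-l}\big).
\]
For $j\ge1$, the power sum $\omega^j+\omega'^{\,j}$ is a homogeneous polynomial of degree $j$ in $(t,y)$, monic in $t$. So $F$ has the required form, and $F(t,0)=t^{m+1}$.

For $|y|=1$ and $t=2\cos\phi$ we have
\[
F(t,y)=2\sum_{l=0}^mg_l(y)\cos\big((m+1-l)\phi\big).
\]
At $\phi=j\pi/(m+1)$, for $j=0,\dots,m+1$, this has sign $(-1)^j$. So there are $m+1$ roots in $(-2,2)$, and the largest exceeds $2\cos\frac{\pi}{m+1}\ge1$. By homogeneity this proves (A).

The terms containing $\omega'$ have order at least $m+2$ in $y$. The others sum to $\omega^{m+1}\sum_{l\le m}g_l(y/\omega)$. This proves (B).
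\end{proof}

If $\ell(v)$ and $y(v)$ are linear in $v$, then $F(1+\ell(v),y(v))$ is real-zero. Its eigenvalues are the numbers $\ell(v)-t_j$, where the $t_j$ are the roots of $F(\cdot,y(v))$.

For the rest of the section fix $K\ge32$, and put
\[
\mu_1:=2,\qquad\mu_2:=1+\frac{16K^2}{\ln^2K},\qquad J:=\lceil16K\ln^2K\rceil .
\]

\begin{lemma}\label{l.extrap}
There are signed measures $\nu_r$ on $[1,2\mu_r-1]$, for $r=1,2$, each of total variation at most $1/(8\ln K)$, such that
\[
u(-1)=J\int u\,d\nu_1+\int u\,d\nu_2
\]
for every real polynomial $u$ of degree at most $K$.
\end{lemma}

\begin{proof}
Let $u\neq0$, and let $U_r$ be the maximum of $|u|$ on $[1,2\mu_r-1]$. Let $\psi$ be the Green function of $\mathbb C\setminus[1,2\mu_2-1]$ with pole at infinity. Then
\[
\psi(-1)=\operatorname{arccosh}\Big(1+\frac2{\mu_2-1}\Big)\le\frac2{\sqrt{\mu_2-1}}=\frac{\ln K}{2K}.
\]
The function $\ln|u|-K\psi$ is subharmonic on $\mathbb C\setminus[1,\infty)$. It is at most $\ln U_2$ everywhere, by the Bernstein--Walsh inequality, and its boundary values on $[1,3]$ are at most $\ln U_1$.

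The map $\alpha\mapsto\sqrt{\alpha-1}$ takes this domain to the upper half-plane. It sends $-1$ to $\sqrt{-2}$, and the two sides of $[1,3]$ to $[-\sqrt2,\sqrt2]$. So $[1,3]$ has harmonic measure $\frac12$ at $-1$. The two-constants theorem (see \cite{ransford}) now gives $\ln|u(-1)|-K\psi(-1)\le\frac12\ln U_1+\frac12\ln U_2$. Hence
\[
|u(-1)|\le\sqrt{KU_1U_2}\le2K(\ln K)\,U_1+\frac{U_2}{8\ln K}\le\frac{JU_1+U_2}{8\ln K}.
\]
Embed the polynomials diagonally in $C[1,3]\oplus C[1,2\mu_2-1]$, normed by the right-hand side. The Hahn--Banach and Riesz representation theorems give the two measures.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Fix $i$ and $r\in\{1,2\}$, and write $\mu=\mu_r$. Make the substitution
\[
t=1+\mu x,\qquad y=\tfrac12\big(\sqrt{\mu^2-\mu}\;x,\ \sqrt\mu\;z\big).
\]
This turns $\omega$ into a power series $\omega_r$ in $(x,z)$ that does not depend on $i$. For $\alpha\in[1,2\mu-1]$ we have $1+\alpha x+z_i=t-2\langle a_\alpha,y\rangle$, where
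\[
a_\alpha:=\Big(\frac{\mu-\alpha}{\sqrt{\mu^2-\mu}},\ -\frac{\mathbf u_i}{\sqrt\mu}\Big),\qquad|a_\alpha|^2\le\frac{\mu-1}{\mu}+\frac1\mu=1 .
\]
By \eqref{e.omega}, $t=\omega+|y|^2/\omega$. Hence
\[
\ln(1+\alpha x+z_i)=\ln\omega_r+\varphi_\alpha(y/\omega_r),\quad\text{where }\varphi_\alpha(w):=\ln\big(1-2\langle a_\alpha,w\rangle+|w|^2\big).
\]
For a unit vector $w$, write $\langle a_\alpha,w\rangle=\cos\phi$. The part of $\varphi_\alpha$ of degree $l$ then has the value $-2\cos(l\phi)/l$ at $w$.

Let $f$ be the truncation of $-\int\varphi_\alpha\,d\nu_r(\alpha)$ at degree $K$. Then
\[
\sum_l\|f_l\|\le\frac1{8\ln K}\sum_{l\le K}\frac2l\le\frac12 .
\]
Lemma~\ref{l.absorb} with $m=K$ therefore gives a real-zero polynomial $Q_r(x,z)$ with
\[
\ln Q_r=\Big(K+1+\int d\nu_r\Big)\ln\omega_r-\int\ln(1+\alpha x+z_i)\,d\nu_r(\alpha)
\]
up to terms of degree greater than $K$. Define
\[
q_i:=(1-x+z_i)\,Q_1^J\,Q_2 .
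\]
This is real-zero, and (B) is clear.

The coefficients of $\ln(1+\alpha x+z_i)$ in degrees up to $K$ are polynomials in $\alpha$ of degree at most $K$. By Lemma~\ref{l.extrap}, the integrals in $\ln q_i$ cancel $\ln(1-x+z_i)$ in these degrees. What remains is a fixed combination of $\ln\omega_1$ and $\ln\omega_2$. This proves (A).

The $K+1$ eigenvalues for $Q_r$ lie within $2|y|$ of $\mu_rx$. At $(1,\mathbf u_i)$ we have $2|y|=\mu_r$, and the eigenvalue $z_i-x$ of the linear factor is $0$. This proves (C). In general $2|y|\le\mu_r|(x,z)|$, so (D) holds with
\[
\Gamma:=2+(K+1)(4J+2\mu_2)=O(K^3/\ln^2K).\qedhere
\]
\end{proof}

\section{{\bf Proof of Part II of the Main Theorem}}\label{s.lower}

Let $K:=16k$, take $\Gamma$ from Theorem 3, and put
\[
N:=\big\lfloor\sqrt{n/(3000\,\Gamma)}\big\rfloor,\qquad M:=(nB)^{40}.
\]
For a suitable absolute constant $c_0$ we have $N\ge\lfloor c_0\sqrt n\,(\ln k)/k^{3/2}\rfloor$. There is nothing to prove unless $N\ge1$, in which case $n\ge3000\,\Gamma$. Part II therefore follows from this restatement.

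\begin{thm}\label{t.lower}
Assume $N\ge1$. For every randomized algorithm of degree $k$ that makes $N-1$ iterations with $B$ directions each, there is a hyperbolic program of degree $n$ and dimension at most $nM^2$ on which it finds a $\frac12$-solution with probability at most $1/n$.
\end{thm}

\subsection{The programs}

Let $V$ be the Euclidean space of vectors $v=(x,z)$ with coordinates
\[
x_{j,i}\quad(1\le j\le N+1),\qquad z_{j,i,i'}\quad(1\le j\le N),
\]
where $i$ and $i'$ run from $1$ to $M$. These correspond to the vertices and edges of a layered graph. Note that $\dim V<nM^2$. The \emph{block} $(j,i)$ consists of $x_{j,i}$ and, if $j\le N$, the vector $z_{j,i}:=(z_{j,i,i'})_{i'}$. Let $\Pi_{j,i}$ be the orthogonal projection onto this block.

A \emph{path} is a sequence $\sigma\in\{1,\dots,M\}^{N+1}$ with $\sigma_1=1$. Given $\sigma$, put $\iota(j,i):=\sigma_{j+1}$ if $i=\sigma_j$, and $\iota(j,i):=1$ otherwise. Define the real-zero polynomial
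\[
Z_\sigma(v):=\prod_{j=1}^N\ \prod_{i=1}^Mq_{\iota(j,i)}(x_{j,i},z_{j,i})\ \prod_{i'=1}^M\Big((1+x_{j+1,i'})^2-\sum_iz_{j,i,i'}^2\Big).
\]
The quadratic factors have eigenvalues $x_{j+1,i'}\pm(\sum_iz_{j,i,i'}^2)^{1/2}$. Write $Z$ for $Z_\sigma$ when $\sigma=(1,\dots,1)$. By Theorem 3(A), all the $Z_\sigma$ have the same linear part, which we call $\tau$.

Let $\mathcal H$ be the space of polynomials on $V$ whose terms have degrees between $2$ and $n$. For $j\le N$, let $\Xi_j\in\mathcal H$ be the truncation at degree $n$ of $\ln q_{\sigma_{j+1}}-\ln q_1$, evaluated on the block $(j,\sigma_j)$. It depends on $\sigma$ only through $\sigma_j$ and $\sigma_{j+1}$. Up to degree $n$, we have $\ln Z_\sigma=\ln Z+\sum_j\Xi_j$.

Put $n_1:=\lfloor n/4\rfloor$, $n_2:=n-n_1$, $L:=110N$ and $\rho:=4n^2$. For a power series $P$ on $V$, define the homogeneous Jensen polynomial
\[
\widehat P(v_0,v):=\sum_{l=0}^{n_1}\frac{n_1!}{(n_1-l)!\;n_1^l}\;P_l(v)\,v_0^{\,n_1-l}.
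\]
For $H\in\mathcal H$, set
\begin{align*}
P^H(v)&:=Z(v)\;\omega(1,v/\rho)^{n+1}\exp H(v),\\
p_H(v_0,v)&:=\widehat{P^H}(v_0,v)\,\Big(v_0-\frac{\tau(v)}{n_2}-\frac{x_{1,1}}L\Big)^{n_2}.
\end{align*}
Then $p_H$ is homogeneous of degree $n$ on $\E:=\R\times V$, and $P^H$ has linear part $\tau$. Our programs minimize $-x_{1,1}$ subject to $v_0=1$ over the cone of $p_H$. The starting data are $e_0:=(1,0)$ and $\eta_0:=n_2/L$, whatever $H$ is.

We take $H=G+\sum_j\Xi_j$, where the polynomial $G$ serves as a mask. Call $G\in\mathcal H$ \emph{small} if
\[
\sum_l(\rho n)^l\,\|G_l\|\le\tfrac12 .
\]

\begin{prop}\label{p.geom}
Let $\sigma$ be a path, let $G$ be small, and let $H=G+\sum_j\Xi_j$. Then $p_H$ is hyperbolic in direction $e_0$, its cone is regular, and $e_0$ is the point of the central path with parameter $\eta_0$. Every $\frac12$-solution $(1,v)$ satisfies
\[
x_{N+1,\sigma_{N+1}}\ge1\quad\text{and}\quad|v|\le20n^2 .
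\]
\end{prop}

For a form $f_l$, let $\|f_l\|_F$ be the Frobenius norm of the associated symmetric tensor. Make $\mathcal H$ a Euclidean space by
\[
\|f\|_*^2:=\sum_{l=2}^n\kappa_l^{-2}\|f_l\|_F^2,\qquad\kappa_l:=M^{-2}(\rho n)^{-l}.
\]
Below, an algorithm may be run on $p_H$ for any $H\in\mathcal H$. We extend it arbitrarily to answers that come from no hyperbolic program.

\begin{prop}\label{p.info}
Let $\sigma$ be a uniformly random path, let $G$ be an independent standard Gaussian vector in $\mathcal H$, and let $H=G+\sum_j\Xi_j$.
\begin{enumerate}
\item $G$ is small with probability at least $\frac12$.
\item Let $(v_0,v)$ be the output of a deterministic algorithm of degree $k$, run on $p_H$ for $N-1$ iterations with $B$ directions each. Then
\[
\Prob\big(x_{N+1,\sigma_{N+1}}^2>M^{-1/2}|v|^2\big)\le2n^{-14}.
\]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t.lower}, assuming the propositions]
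By conditioning on the random seed, (B) also holds for randomized algorithms. Suppose $G$ is small and the output is a $\frac12$-solution. Since $M^{-1/2}(20n^2)^2<1$, Proposition~\ref{p.geom} shows that the event in (B) occurs. So, conditioned on $G$ being small, the algorithm succeeds with probability at most $4n^{-14}\le1/n$. The same bound then holds for some fixed $\sigma$ and some fixed small $G$.
\end{proof}

\subsection{Proof of the first proposition}

The next lemma shows that passing from $P$ to $\widehat P$ preserves each constraint up to a constant factor, as long as $P_1(v)=O(n)$.

\begin{lemma}\label{l.jensen}
Let $P$ be real-zero, and let $\lambda_i$ be the $P$-eigenvalues of $v$. Then $\widehat P(\cdot,v)$ is monic and real-rooted, and the mean of its roots is $-P_1(v)/n_1$. Its largest root $\beta(v)$ satisfies
\[
\beta(v)\le\sum_i\max\{0,-\lambda_i\}.
\]
If $-a<0$ is one of the $\lambda_i$, then also
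\[
\beta(v)\ge\Big(1-\frac1{n_1}\Big)a-\frac{P_1(v)}{n_1}.
\]
\end{lemma}

\begin{proof}
Since $P_l(v)=E_l(\lambda)$, we have
\[
\widehat P(t,v)=\prod_i\Big(1+\frac{\lambda_i}{n_1}\frac d{dt}\Big)\,t^{n_1}.
\]
Consider one factor acting on a monic real-rooted polynomial $f$ of degree $n_1$, with largest root $\beta$ and mean root $\alpha$. The result $f+\lambda f'/n_1$ is monic, is real-rooted because $f'$ interlaces $f$, and has mean root $\alpha-\lambda/n_1$. On $(\beta,\infty)$ the function $f'/(n_1f)$ decreases from $\infty$ to $0$, and by convexity
\[
\frac1{t-\alpha}\le\frac{f'(t)}{n_1f(t)}\le\frac1{t-\beta}.
\]
So if $\lambda\ge0$, the largest root does not increase. If $\lambda=-a<0$, the new largest root lies in $[\alpha+a,\ \beta+a]$. The upper bound follows by induction. For the lower bound, apply the factor with $\lambda_i=-a$ last; at that stage $\alpha=-(P_1(v)+a)/n_1$.
\end{proof}

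\begin{proof}[Proof of Proposition \ref{p.geom}]
We first realize the mask as a real-zero factor. Let $f(w)$ be the truncation of $G(\rho w/(1+|w|^2))$ at degree $n$. Up to that degree, the series $(1+|w|^2)^{-1}$ has at most $n$ nonzero homogeneous parts, each of norm $1$. Hence $\sum_l\|f_l\|\le\sum_l(\rho n)^l\|G_l\|\le\frac12$. Let $F$ be given by Lemma~\ref{l.absorb} with $m=n$, and put $R(v):=F(1,v/\rho)$.

For $t=1$ and $w=y/\omega$, equation \eqref{e.omega} gives $y=w/(1+|w|^2)$. So up to degree $n$,
\[
\ln R(v)=(n+1)\ln\omega(1,v/\rho)+G(v).
\]
Thus $P^H$ agrees up to degree $n$ with the real-zero polynomial $P:=Z_\sigma R$, and $\widehat{P^H}=\widehat P$. The $n+1$ eigenvalues of $v$ for $R$ are at most $2|v|/\rho$ in absolute value, and the smallest is at most $-|v|/\rho$.

By Lemma~\ref{l.jensen}, $p_H$ is hyperbolic in direction $e_0$. The point $(1,v)$ is feasible exactly when
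\begin{equation}\label{e.feas}
\beta(v)\le1\quad\text{and}\quad\tau(v)/n_2+x_{1,1}/L\le1 .
\end{equation}
Every $v\ne0$ has a negative $P$-eigenvalue, so the largest root of $\widehat P(\cdot,v)$ exceeds the mean root. Hence the origin is the only point of $\E$ whose eigenvalues for $p_H$ all vanish, and the cone is regular. Also $p_H(e_0)=1$, and the linear part of $p_H(1,v)$ is $-\eta_0x_{1,1}$. So $e_0$ is on the central path, with duality gap $n/\eta_0=nL/n_2\le4L/3$.

Next we exhibit a good feasible point. Let $v$ have the value $99N$ in the coordinates $x_{j,\sigma_j}$ and $z_{j,\sigma_j,\sigma_{j+1}}$, and $0$ elsewhere. By Theorem 3(C), its $Z_\sigma$-eigenvalues are non-negative. Since $|v|\le198N^2\le n$, the absolute values of its $R$-eigenvalues sum to at most $2(n+1)n/\rho\le1$. So $\beta(v)\le1$. By Theorem 3(D),
\[
\tau(v)\le99N\cdot N(\sqrt2\,\Gamma+2)\le198\,\Gamma N^2\le n_2/10 .
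\]
As $x_{1,1}=0.9L$, the conditions \eqref{e.feas} hold. Therefore $\val\le-0.9L$.

Now let $(1,v)$ be any $\frac12$-solution. Then $x_{1,1}\ge0.9L-2L/3\ge22N$, and so $\tau(v)\le n_2$ by \eqref{e.feas}. By Lemma~\ref{l.jensen}, every negative $P$-eigenvalue $-a$ of $v$ satisfies
\[
a\le\frac{n_1+n_2}{n_1-1}\le5 .
\]
Applied to the factor $R$, this gives $|v|\le5\rho=20n^2$. Applied to the linear factors from Theorem 3(B) and to the quadratic factors of $Z_\sigma$, it gives
\[
z_{j,\sigma_j,\sigma_{j+1}}\ge x_{j,\sigma_j}-5,\qquad x_{j+1,\sigma_{j+1}}\ge z_{j,\sigma_j,\sigma_{j+1}}-5 .
\]
Hence $x_{N+1,\sigma_{N+1}}\ge22N-10N\ge1$.
\end{proof}

\subsection{Proof of the second proposition}

For a subspace $W\subseteq V$, let $\mathcal I_W$ be the homogeneous ideal of polynomials whose derivatives of order at most $k$ vanish on $W$. In orthonormal coordinates adapted to $W\oplus W^\perp$, this ideal is spanned by the monomials of degree greater than $k$ in the coordinates of $W^\perp$. Let $\pi_W:\mathcal H\to\mathcal H$ delete these monomials. The Frobenius norm is orthogonally invariant, and distinct monomials are orthogonal. So $\pi_W$ is the orthogonal projection with kernel $\mathcal I_W\cap\mathcal H$, and its range grows with $W$.

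Let $\Pi_W$ be the orthogonal projection of $V$ onto $W$. Define the \emph{overlaps}
\[
o_j(W):=\tr(\Pi_{j,\sigma_j}\Pi_W),\qquad1\le j\le N+1 .
\]

\begin{lemma}\label{l.signal}
If $j\le N$ and $o_j(W)\le M^{-1/2}$, then $\|\pi_W\Xi_j\|_*\le n^{-16}$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_{j,\sigma_j}$, and let $\Xi_{j,l}$ be the part of $\Xi_j$ of degree $l$. It vanishes for $l\le K$, by Theorem 3(A). For $l>K$, \eqref{e.log} and Theorem 3(D) give $\|\Xi_{j,l}\|\le2\Gamma^l/l\le n^l$.

By Banach's theorem \cite{banach}, a symmetric multilinear form on a Euclidean space has the same norm as its restriction to the diagonal. Since $\Xi_{j,l}$ depends only on $\Pi v$, its tensor $\Theta$ satisfies
\[
|\Theta[v_1,\dots,v_l]|\le n^l\prod_i|\Pi v_i| .
\]
Take an orthonormal basis adapted to $W\oplus W^\perp$. Then $\|\pi_W\Xi_{j,l}\|_F^2$ is the sum of $\Theta[v_1,\dots,v_l]^2$ over the tuples of basis vectors with at least $l-k$ entries in $W$. The sum of $|\Pi v|^2$ is $o_j(W)$ over the basis of $W$, and $M+1$ over the whole basis. Hence
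\[
\|\pi_W\Xi_{j,l}\|_F^2\le n^{2l}\binom lk\,o_j(W)^{l-k}(M+1)^k\le(4n^2)^l\,M^{3k/2-l/2}.
\]
For $l>16k$ we have $4+3k/2\le l/4$. Since $\rho n=4n^3$ and $M^{1/4}\ge n^{10}$,
\[
\kappa_l^{-2}\|\pi_W\Xi_{j,l}\|_F^2\le\big(64\,n^8M^{-1/4}\big)^l\le n^{-l}.
\]
The sum of these bounds over $l>32$ is at most $n^{-32}$.
\end{proof}

\begin{lemma}\label{l.gauss}
A deterministic procedure observes $\pi_1H,\dots,\pi_tH$, where the $\pi_i$ are orthogonal projections of $\mathcal H$ with increasing ranges, each determined by the earlier observations. Let $G$ be standard Gaussian, and fix $f,f'\in\mathcal H$ and $\zeta>0$. The laws of the observations for $H=G+f+f'$ and for $H=G+f$ are within total variation distance
\[
\zeta+\Prob\big(\|\pi_tf'\|_*>\zeta\big),
\]
where the probability is taken for $H=G+f+f'$.
\end{lemma}

\begin{proof}
Halt the procedure just before it first uses a projection with $\|\pi_if'\|_*>\zeta$. Given the past, the new information $(\pi_i-\pi_{i-1})H$ is Gaussian with identity covariance on the range of $\pi_i-\pi_{i-1}$, where $\pi_0:=0$. Its means in the two cases differ by $(\pi_i-\pi_{i-1})f'$. These vectors are orthogonal, and up to halting their squared norms sum to at most $\zeta^2$.

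By the chain rule, the relative entropy between the two halted records is at most $\zeta^2/2$. By Pinsker's inequality, their total variation distance is at most $\zeta/2$. Halting occurs exactly when $\|\pi_tf'\|_*>\zeta$ in the original run, and otherwise the record is unchanged. Splitting any event according to whether halting occurs gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.info}]
(A) On the unit sphere, $X:=G_l/\kappa_l$ is a centered Gaussian process with covariance $\langle v,v'\rangle^l$. Thus
\[
\mathbb E\,(X(v)-X(v'))^2=2-2\langle v,v'\rangle^l\le l\,|v-v'|^2 .
\]
The Sudakov--Fernique inequality (see \cite{vershynin}) says that, of two centered Gaussian processes, the one with smaller increment variances has the smaller expected maximum. Comparing $X$ with a random linear form gives $\mathbb E\max X\le\sqrt{l\dim V}\le nM$. By symmetry, $\mathbb E\max|X|\le1+2\,\mathbb E\max X\le3nM$. So $\sum_l(\rho n)^l\|G_l\|$ has expectation at most $3n^2/M\le\frac14$, and Markov's inequality gives (A).

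(B) For $t<N$, let $W_t$ be the span of the $V$-components of all directions named in the first $t$ iterations. Let $W_N$ be spanned by $W_{N-1}$ and the output $v$. Then $\dim W_t\le nB$.

Replacing $H$ by $\pi_WH$ changes each homogeneous part of $P^H$ by an element of $\mathcal I_W$. It therefore leaves the derivatives of $p_H$ of order at most $k$ unchanged on $\R\times W$. By \eqref{e.jet}, the answers in iteration $t$ are determined by $\pi_{W_t}H$. We may thus regard $\pi_{W_t}H$ as the $t$th observation. Each $W_t$ is a function of the first $t-1$ observations.

For $0\le t\le N$, let $\Prob_t$ refer to the experiment with $H=G+\sum_{j\le t}\Xi_j$. The true experiment is $\Prob_N$. For $t<N$, let $d_t$ be the total variation distance between the laws, under $\Prob_N$ and $\Prob_t$, of $\sigma$ together with the first $t$ observations. Then $d_0=0$. For $1\le t\le N$, let $\mathcal B_t$ be the event that
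\[
o_j(W_t)>M^{-1/2}\quad\text{for some $j$ with $t<j\le N+1$.}
\]

Under $\Prob_{t-1}$, the polynomial $H$ is independent of $\sigma_{t+1},\dots,\sigma_{N+1}$, and hence so is $W_t$. Since $\sum_i\tr(\Pi_{j,i}\Pi_{W_t})\le\dim W_t$, each overlap with $j>t$ has expectation at most $nB/M$. By Markov's inequality, $\Prob_{t-1}(\mathcal B_t)\le n^2BM^{-1/2}\le n^{-15}$. The event $\mathcal B_t$ is determined by $\sigma$ and the first $t-1$ observations, so
\[
\Prob_N(\mathcal B_t)\le d_{t-1}+n^{-15}.
\]

Given $\sigma$, the experiments $\Prob_N$ and $\Prob_t$ differ by the shift $f'=\sum_{j>t}\Xi_j$. Outside $\mathcal B_t$, Lemma~\ref{l.signal} gives $\|\pi_{W_t}f'\|_*\le n^{-15}$. Applying Lemma~\ref{l.gauss} for each $\sigma$ and averaging, we get for $1\le t<N$
\[
d_t\le\Prob_N(\mathcal B_t)+n^{-15}.
\]
By induction, $\Prob_N(\mathcal B_N)\le2Nn^{-15}\le2n^{-14}$. Outside $\mathcal B_N$, the output $v\in W_N$ satisfies
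\[
x_{N+1,\sigma_{N+1}}^2\le o_{N+1}(W_N)\,|v|^2\le M^{-1/2}|v|^2 .\qedhere
\]
\end{proof}

This completes the proof of the Main Theorem.

\section{{\bf Proof of Theorem 2}}\label{s.swath}

\begin{thm}
If $(e,s^*,\eta)$ is $\Delta$-central and $m$ is an integer with $\Delta+1<m\le n$, then $e\in\swath(n-m)$.
\end{thm}

\begin{proof}
Necessarily $\Delta\ge0$, so $m\ge2$. Let $x$ lie in the closed hyperbolicity cone of $p_e^{(n-m)}$, and let $\lambda$ be its vector of eigenvalues in direction $e$. By \cite[Proposition 18 and Theorem 20]{renegar06}, this means that $E_j(\lambda)\ge0$ for $1\le j\le m$. The cases $j=1,2$ give $g_e^*x\ge\|x\|_e$.

Suppose $-a<0$ is an eigenvalue, and let $\lambda'$ list the others. Since $E_j(\lambda)=E_j(\lambda')-aE_{j-1}(\lambda')$, induction gives $E_j(\lambda')\ge aE_{j-1}(\lambda')>0$ for $j\le m$. By Newton's inequalities, $jE_j(\lambda')/E_{j-1}(\lambda')$ is non-increasing for these $j$. Hence $ma\le E_1(\lambda')=g_e^*x+a$.

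It follows that $x+\frac{g_e^*x}{m-1}\,e\in\Lp$. Apply to this point the functional $s^*-g_e^*$, which lies in $\Lp^*$ and is at most $\Delta$ at $e$. We obtain
\[
s^*x\ge\Big(1-\frac\Delta{m-1}\Big)g_e^*x\ge\Big(1-\frac\Delta{m-1}\Big)\|x\|_e .
\]
On $\{x:Ax=b\}$, the functionals $s^*$ and $\eta c^*$ differ by a constant. So the relaxed program has compact sublevel sets. It is feasible, and therefore has an optimal solution.
\end{proof}

\end{document}
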